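\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Infinitely many energy levels\\
for periodic nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation
\[ -\Delta u+V(x)u=a(x)|u|^{p-1}u,\qquad u\in H^1(\R^N), \]
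where $V$ and $a>0$ are periodic, $-\Delta+V$ is positive and $p$ is
subcritical. We prove that for $N\ge2$ its solutions have infinitely many
different energies. The statement is false for $N=1$. We assume no symmetry
beyond periodicity, and none of the finiteness, nondegeneracy or splitting
conditions on the set of solutions which are required in multibump
constructions.
\end{abstract}

\section{Introduction}

Waves in photonic crystals and optical lattices are often modelled by the
equation
\[ i\partial_t\psi+\Delta\psi-V(x)\psi+a(x)|\psi|^{p-1}\psi=0,
   \qquad (t,x)\in\R\times\R^N, \]
with periodic coefficients, see \cite{P}. Looking for standing waves
$\psi=e^{i\lambda t}u(x)$ with $u$ real, and absorbing $\lambda$ in $V$, one
arrives at
\begin{equation}\label{eq:main}
 -\Delta u+V(x)u=a(x)|u|^{p-1}u,\qquad u\in H^1(\R^N).
\end{equation}
We work under the following hypotheses.
\begin{itemize}
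\item[(H1)] $V$ and $a$ are H\"older continuous and $\Z^N$-periodic, and $a>0$.
\item[(H2)] The spectrum of $-\Delta+V$ is contained in $(0,\infty)$.
\item[(H3)] $p>1$, and $p<\frac{N+2}{N-2}$ if $N\ge3$.
\end{itemize}
The solutions of \eqref{eq:main} are the critical points of the energy
\[ I(u)=\frac12\int_{\R^N}|\nabla u|^2+Vu^2\,dx
        -\frac1{p+1}\int_{\R^N}a|u|^{p+1}\,dx. \]
It is classical that $I$ has a least positive critical value $c_0$. The
solutions at this level are called ground states. We ask whether $I$ always
has infinitely many critical values, as it does on a bounded domain. Earlier
results have come from two sources.

The first is symmetry. For constant coefficients and $N\ge2$, the radial
solutions of Strauss \cite{St} and of Berestycki and Lions \cite{BL} have
unbounded energies. Still for constant coefficients, Musso, Pacard and Wei
\cite{MPW} constructed solutions made of many positive and negative bumps
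placed along a balanced planar network. Networks without symmetry were treated
in \cite{AMPW}. Both papers need a nondegenerate ground state; for
constructions in a symmetry class which avoid this, see \cite{TW} and the
references there. In all these works the equation is invariant under Euclidean
motions.

The second source is variational gluing, introduced by S\'er\'e \cite{Se} and
developed for periodic elliptic equations by Coti Zelati and Rabinowitz
\cite{CR}. In \cite{CR} solutions with energy near $kc_0$ are found for every
$k$, provided that
\begin{itemize}
\item[($*$)] for some $\e>0$ there are only finitely many $\Z^N$-orbits of
solutions with energy below $c_0+\e$.
\end{itemize}
It follows that there are always infinitely many orbits of solutions, see also
\cite{KS,SW}. However, if ($*$) fails, this argument allows all these orbits
to lie on the level $c_0$. That is exactly what happens for $N=1$ and constant
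coefficients.

Condition ($*$) is hard to check, and it has been weakened several times.
Ackermann and Weth \cite{AW} replaced it by a splitting condition on the set of
ground states. Ackermann \cite{A} used a local degree, and Arioli, Szulkin and
Zou \cite{ASZ} used critical groups. Results for generic coefficients are given
in \cite{ACM}. These constructions all start from a compact set of solutions
which is isolated from the other solutions. No such set is known to exist for
general $V$ and $a$, and there is none if, for instance, the coefficients are
independent of one variable.

The purpose of this paper is to show that, from dimension two on, no condition
on the set of solutions is needed.

\begin{theorem}\label{thm:main}
Let $N\ge2$ and assume (H1)--(H3). Then $I$ has infinitely many critical
values. That is, \eqref{eq:main} has a sequence of solutions with pairwise
different energies.
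\end{theorem}

\begin{remark}
The restriction $N\ge2$ is necessary, since all nontrivial $H^1$ solutions of
$-u''+u=|u|^{p-1}u$ have the same energy.
\end{remark}

\begin{remark}
If the positive solutions of \eqref{eq:main} have only finitely many energies,
Theorem \ref{thm:main} gives infinitely many energy levels of sign-changing
solutions. In general we do not determine the sign of the solutions, and we do
not prove that their energies are unbounded.
\end{remark}

Let $P$ be the set of positive ground states. As little is known about $P$, the
interaction of distant ground states can only be estimated up to constant
factors. We compare these estimates with the sublevel sets of the functional
through two maps $\Phi$ and $\Psi$ between pairs of spaces, where $\Psi$
records the position of each bump and a coordinate along its mountain pass
direction. For a single bump this device is due to Cingolani, Jeanjean and
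Tanaka \cite{CJT}. We use it twice.

First we use at most $N+1$ positive bumps. We show that if $I$ has finitely
many critical values, then the homology of $P$ is finite. Bumps can then be
moved in $\R^N$ freely, in a homological sense. The proof is a version for
chain complexes of Mayer's expansion in connected graphs \cite{R}. It ends with
a finite generation argument for tensor powers, of the kind used in group
theory by Bieri and Groves \cite{BG}.

Then we use many bumps of both signs, placed on a wheel. As in \cite{MPW},
chains of positive bumps act as cables and chains of alternating bumps act as
struts. Here lengths are measured in the norm which governs the decay of the
Green function, so there is no rotational symmetry and the wheel need not be
planar. We build it from a shortest centrally symmetric polygon on the unit
sphere, a discrete version of Sch\"affer's girth curve \cite{Sch}. The unknown
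constants in the interaction are overcome by taking many spokes. We obtain only
Palais--Smale sequences, and we conclude from the arithmetic of their levels.
Arguments of this last type appear in \cite{DS,Z} for asymptotically constant
potentials.

Section \ref{sec:2} collects properties of the ground states. The maps $\Phi$
and $\Psi$ are introduced in Section \ref{sec:3}, and the homology of $P$ is
studied in Section \ref{sec:4}. Section \ref{sec:5}, which is finite
dimensional, contains the construction of the wheel. The proof of Theorem
\ref{thm:main} is completed in Section \ref{sec:6}.

\section{Preliminaries}\label{sec:2}

We write $\|\cdot\|_r$ for the norm of $L^r=L^r(\R^N)$ and
$\langle u,v\rangle=\int uv\,dx$. The letters $c,C$ denote positive constants,
and $A\asymp B$ means $cB\le A\le CB$. Homology is singular homology with
coefficients in $\F_2$.

\subsection{The Green function}

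Let $G$ denote both $(-\Delta+V)^{-1}$ and its kernel, which is positive. We
need the following consequence of the asymptotic formula of Murata and Tsuchida
\cite{MT}.

\begin{theorem}\label{thm:MT}
There is a norm $\|\cdot\|$ on $\R^N$, smooth away from $0$, whose Hessian at
each $t\ne0$ has kernel exactly $\R t$, such that
\[ G(x,y)\asymp g(x-y)\quad\hbox{for }\|x-y\|\ge1,\qquad
   g(x)=(1+\|x\|)^{-\frac{N-1}2}e^{-\|x\|}. \]
\end{theorem}

This norm is the support function of the set of $\zeta\in\R^N$ for which the
principal periodic eigenvalue of $e^{-\zeta\cdot x}(-\Delta+V)e^{\zeta\cdot x}$
is nonnegative. That eigenvalue is an even analytic function of $\zeta$ with
negative definite Hessian. Distances and balls in $\R^N$ will refer to
$\|\cdot\|$, and we write $g(d)$ for the value of $g$ on $\{\|x\|=d\}$.

Since $g(x-y)\le g(x)/g(y)$, we have
\begin{equation}\label{eq:conv}
 g*g^\theta+Gg^\theta\le C_\theta\,g^{\min\{\theta,1\}}
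 \qquad\hbox{for }\theta>0,\ \theta\ne1.
\end{equation}
Moreover,
\begin{equation}\label{eq:cpt}
 |h_n|\le Cg^p,\quad h_n\to0\hbox{ weakly}^*\hbox{ in }L^\infty
 \quad\Longrightarrow\quad \sup|Gh_n|/g\to0.
\end{equation}
Indeed, by \eqref{eq:conv} with $1<\theta<p$, the part of $h_n$ outside a large
ball $B$ contributes little. By local elliptic estimates, the functions
$G(x,\cdot)/g(x)$, $x\in\R^N$, form a precompact subset of $L^1(B)$.

\subsection{A dual functional}

Let $r=(p+1)/p\in(1,2)$. The operator $K=a^{1/(p+1)}Ga^{1/(p+1)}$ is positive
definite and bounded from $L^r$ to $L^{p+1}$. We set
\[ J(v)=\frac1r\|v\|_r^r-\frac12\langle Kv,v\rangle,\qquad
   J^\ell=\{v\in L^r;\ J(v)\le\ell\}. \]
The critical points of $I$ and $J$ correspond through $v=a^{1/r}|u|^{p-1}u$,
with $I(u)=J(v)$. We call $\ell$ a \emph{PS level} if $J(v_n)\to\ell$ and
$J'(v_n)\to0$ for some sequence $(v_n)$. Such a sequence is bounded, and
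$u_n=G(a^{1/(p+1)}v_n)$ satisfies $v_n-a^{1/r}|u_n|^{p-1}u_n\to0$ in $L^r$.
Hence $I(u_n)\to\ell$ and $I'(u_n)\to0$, and the standard splitting theorem
applies, see \cite{CR,A}.

\begin{theorem}\label{thm:split}
If $I(u_n)\to\ell$ and $I'(u_n)\to0$, there are finitely many nontrivial
solutions $u^i$ and points $z_n^i\in\Z^N$ such that, along a subsequence,
$u_n-\sum_iu^i(\cdot-z_n^i)\to0$ in $H^1$, and $\ell=\sum_iI(u^i)$.
\end{theorem}

For $v\ne0$ the function $t\mapsto J(tv)$, $t>0$, has a unique maximum point,
which we denote by $1/\alpha(v)$. We put
\[ e(v)=J(v/\alpha(v))-c_0. \]
By Ekeland's principle and Theorem \ref{thm:split}, the minimum of $J$ on
$\{\alpha=1\}$ is $c_0$, and minimizing sequences are precompact up to
translations in $\Z^N$. Since $G>0$, minimizers do not change sign. From now on
$P\subset L^r$ is the set of positive minimizers. Thus $P/\Z^N$ is compact,
$e\ge0$, and $v/\alpha(v)$ is close to $P\cup(-P)$ when $e(v)$ is small.

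\subsection{Center of mass and ground states}

Let $\bar v(x)=\int_{B(x,1)}|v|$, and fix $\e_0>0$ with $\max\bar w\ge4\e_0$
for all $w\in P$. As in \cite{BW}, we define
\[ \beta(v)=\frac{\int x\,(\bar v-\e_0)_+\,dx}{\int(\bar v-\e_0)_+\,dx}
   \qquad\hbox{if }\max\bar v>\e_0. \]
This map is continuous and commutes with translations. Results of the following
type are due to Ackermann and Dancer \cite{AD}. We include a proof.

\begin{lemma}\label{lem:P}
\begin{itemize}
\item[(i)] $Kw=w^{1/p}\asymp g(\cdot-\beta(w))$, uniformly in $w\in P$.
\item[(ii)] $P/\Z^N$ is a compact absolute neighborhood retract.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume $\beta(w)\in[0,1]^N$. The corresponding solutions
$u=G(au^p)$ form a compact set. So they are uniformly bounded, they tend to $0$
uniformly at infinity, and $u\ge cg$. For every $\e>0$ we get
$u\le\e Gu+C_\e g$. Fix $\theta\in(1/p,1)$. As $G$ is bounded on $L^\infty$ and
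on $g^\theta L^\infty$, iteration with a small $\e$ gives $u\le Cg^\theta$.
Then $u\le CGg^{p\theta}\le Cg$.

(ii) Let $X$ be the space of continuous functions with finite norm
$\sup|u|/g$. By (i) and \eqref{eq:cpt}, the map $w\mapsto u$ embeds $P$ in the
open subset $\{\inf u/g>0\}$ of $X$. On this subset $u\mapsto G(au^p)$ is real
analytic, by the binomial series, and its derivative is compact by
\eqref{eq:cpt}. By Lyapunov--Schmidt reduction, its fixed point set is locally
a real analytic set of finite dimension. The analytic function
$u\mapsto J(a^{1/r}u^p)$ is critical on this set, hence locally constant on it.
So $P$ is locally homeomorphic to an analytic set. It is therefore finite
dimensional and locally contractible \cite{L}, which gives (ii).
\end{proof}

By (ii), for small $\delta_1>0$ the $\delta_1$-neighborhood of $P$ in $L^r$
retracts onto $P$, equivariantly under $\Z^N$. We set
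\[ \cU=\{v\ne0;\ \tfrac12<\alpha(v)<2,\ \dist(v/\alpha(v),P)<\delta_1\} \]
and let $\pi(v)\in P$ be the image of $v/\alpha(v)$ under the retraction. For
small $\delta_1$ the sets $\cU$ and $-\cU$ are a positive distance apart,
$\beta$ is defined on $\cU$, and $\|\beta(v)-\beta(\pi(v))\|\le C$.

\begin{lemma}\label{lem:dec}
Let $\delta_1$ be small. Every $v\in\cU$ with $\alpha(v)=1$ can be written as
$v=v'+v''$, with $|v''|\le|v|$, in such a way that
\[ |v'|\le Cg^p(\cdot-\beta(v)),\qquad \|v''\|_r^r\le Ce(v). \]
For two such functions,
$\langle Kv_1',v_2'\rangle\asymp g(\beta(v_1)-\beta(v_2))$.
\end{lemma}

\begin{proof}
Let $w=\pi(v)$ and $g_w=g(\cdot-\beta(w))$. Let $v'$ be the truncation of $v$
at $\pm Ag_w^p$, where the constant $A$ is so large that $w\le Ag_w^p$. Then
$|v'-w|\le\min\{|v-w|,2Ag_w^p\}$, so \eqref{eq:cpt} gives
$K|v'-w|\le o(1)g_w$ as $\delta_1\to0$. With Lemma \ref{lem:P}(i) and
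\eqref{eq:conv} this proves the last assertion. It also gives $K|v'|\le Cg_w$,
with $C$ independent of $A$.

The number $t=1/\alpha(v')$ is close to $1$, and
\[ c_0\le J(tv')\le J(tv)-\frac{t^r}r\int(|v|^r-|v'|^r)
   +C\int g_w|v''|+C\|v''\|_r^2. \]
Here $J(tv)\le c_0+e(v)$ and
$|v|^r-|v'|^r\ge\frac12|v''|^r+\frac12A^{1/p}g_w|v''|$. Since $r<2$, the last
two terms are absorbed if we take $A$ large and then $\delta_1$ small.
\end{proof}

\section{A neighborhood of sums of ground states}\label{sec:3}

Let $k\ge2$ and $s\in\{\pm1\}^k$, and let $\fS$ be the group of permutations of
$\{1,\dots,k\}$ which preserve $s$. In this section \emph{no constant depends
on $k$ or $s$}. For $y\in(\R^N)^k$ we put $D(y)=\min_{i\ne j}\|y_i-y_j\|$ and
\[ \cR(y)=\sum_{i<j,\ s_i\ne s_j}g(y_i-y_j),\qquad
   \cA(y)=\sum_{i<j,\ s_i=s_j}g(y_i-y_j). \]
These are the repulsive and the attractive interactions. Let $\cV_j(y)$ be the
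set of points closer to $y_j$ than to every other $y_i$. The norm being
strictly convex, these sets cover $\R^N$ up to a null set.

\subsection{The set $\Omega$}

For a large $R_0$ and a small $\delta_2$, let $\widetilde\Omega$ be the set of
$(v,y)\in L^r\times(\R^N)^k$ such that
\[ D(y)>R_0+k,\quad v_j:=s_jv\,1_{\cV_j(y)}\in\cU,\quad \beta(v_j)=y_j,\quad
   \sum_je(v_j)<\delta_2. \]
Let $\Omega$ be its projection to $L^r$.

\begin{lemma}\label{lem:low}
The set $\Omega$ is open, and $\widetilde\Omega\to\Omega$ is a covering with
group $\fS$. If $(v,y)\in\widetilde\Omega$ and $\alpha(v_j)=1$ for all $j$,
then
\[ J(v)\ge kc_0+\frac12\sum_je(v_j)+c\,\cR(y)-C\cA(y). \]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:dec} to each $v_j/\alpha(v_j)$. On $\cV_j$ we get
$|v|\le Cg^p(\cdot-y_j)+2|v_j''|$, and $\sum\|v_j''\|_r^r\le C\delta_2$. Hence
$\bar v\le\e_0/2$ outside balls of a fixed radius around the $y_j$, and $y_j$
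is the center of mass of $(\bar v-\e_0)_+$ in its ball. So $v$ determines $y$
up to $\fS$. The same formula defines continuous centers for all functions near
$v$. This proves the first assertion.

For the second, write $D=D(y)$. We have
\begin{equation}\label{eq:exp}
 J(v)=\sum_jJ(v_j)-\sum_{i<j}s_is_j\langle Kv_i,v_j\rangle,
\end{equation}
and $\langle Kv_i',v_j'\rangle\asymp g(y_i-y_j)$. The $v_j''$ have disjoint
supports, so
\[ \sum_{i\ne j}|\langle Kv_i'',v_j''\rangle|
   \le C\Big(\sum_j\|v_j''\|_r^r\Big)^{2/r}\le\frac14\sum_je(v_j). \]
For $i\ne j$ we have $\|x-y_i\|\ge D/2$ on $\cV_j$. By the inequalities of
H\"older and Young,
\begin{align*}
 \sum_{i\ne j}|\langle Kv_i',v_j''\rangle|
 &\le CkD^Ne^{-D/2}\sum_j\|v_j''\|_r\\
 &\le\frac14\sum_je(v_j)+Ck\big(kD^Ne^{-D/2}\big)^{p+1}.
\end{align*}
As $p>1$ and $k\le D$, the last term is $o(g(D))$ when $R_0\to\infty$. It is
absorbed because $g(D)\le\cR+\cA$.
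\end{proof}

\subsection{The maps $\Phi$ and $\Psi$}

For $Y\subset(\R^N)^k$ we write
$\widehat Y=\{w\in P^k;\ (\beta(w_1),\dots,\beta(w_k))\in Y\}$. For a large
constant $C_0$ we put
\[ F^+=C_0\cR-C_0^{-1}\cA,\qquad F^-=C_0^{-1}\cR-C_0\cA. \]

\begin{proposition}\label{prop:maps}
There are $C_0,R_1,\delta_0>0$ with the following property. Let
$Y_0\subset Y$ and $Z_0\subset Z$ be subsets of $\{D\ge R_1+k\}$, with $Z_0$
and $Z$ closed and $\fS$-invariant. Let $-\delta_0\le E_0\le E_1\le\delta_0$
and suppose that
\begin{equation}\label{eq:link}
\begin{aligned}
 &F^+\le E_1\hbox{ on }Y,&\qquad &F^+\le E_0\hbox{ on }Y_0,\\
 &F^->E_0\hbox{ on }Z,& &F^->E_1\hbox{ on }Z_0.
\end{aligned}
\end{equation}
If $[kc_0+E_0,kc_0+E_1]$ contains no PS level, then
\[ \sum_{\sigma\in\fS}\sigma_*:\ H_*(\widehat Y,\widehat Y_0)\to
   H_*(P^k\setminus\widehat Z_0,P^k\setminus\widehat Z) \]
is the zero map.
\end{proposition}

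\begin{proof}
Let $\ell_i=kc_0+E_i$ and $Q=[\frac34,\frac54]^k$. We define
$\Phi:Q\times\widehat Y\to\widetilde\Omega$ and
$\Psi:\widetilde\Omega\to\R^k\times P^k$ by
\begin{gather*}
 \Phi(t,w)=\Big(\sum_js_jt_jw_j1_{\cV_j(y)},\ y\Big),\qquad
   y_j=\beta(t_jw_j),\\
 \Psi(v,y)=\big((\alpha(v_j))_j,(\pi(v_j))_j\big).
\end{gather*}
For large $R_1$, truncation to $\cV_j$ does not change the center of $t_jw_j$.
Also
\[ J(tw_j1_{\cV_j})\le J(tw_j)+t^2\int_{\R^N\setminus\cV_j}w_j^r
   \qquad\hbox{for }t>0, \]
and the sum of these integrals is $o(g(D))$. So $\Phi$ does take values in
$\widetilde\Omega$. By \eqref{eq:exp} and Lemma \ref{lem:P}(i),
\[ J(\Phi(t,w))\le\sum_jJ(t_jw_j)+C\cR(y)-c\,\cA(y). \]
Moving each center by a bounded amount changes $\cR$ and $\cA$ by bounded
factors, and we choose $C_0$ large enough to absorb these factors. For
$t\in\partial Q$ we have $\sum J(t_jw_j)\le kc_0-2\delta_0$ if $\delta_0$ is
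small. Thus $\Phi$, followed by the projection to $\Omega$, maps the pair
$(Q,\partial Q)\times(\widehat Y,\widehat Y_0)$ to $(J^{\ell_1},J^{\ell_0})$.

Let $\one=(1,\dots,1)$, and let $\mathcal B$ be the set of
$v\in\Omega\cap J^{\ell_1}$ with $\Psi(v,y)\in\{\one\}\times\widehat Z$. By
Lemma \ref{lem:low}, $\mathcal B$ does not meet $J^{\ell_0}$, and $\Psi$ omits
$\{\one\}\times\widehat Z_0$ over $J^{\ell_1}$. The same lemma gives
$\sum e(v_j)\le4\delta_0$ on $\mathcal B$. For small $\delta_0$ and large
$R_1$, the strict inequalities defining $\widetilde\Omega$ therefore hold on
$\mathcal B$ with a uniform margin. Since the centers remain bounded along a
convergent sequence, $\mathcal B$ is closed.

By the deformation lemma, $H_*(J^{\ell_1},J^{\ell_0})=0$. So for
$\zeta\in H_*(\widehat Y,\widehat Y_0)$ the image of $[Q]\times\zeta$ vanishes
in
\[ H_*(J^{\ell_1},J^{\ell_1}\setminus\mathcal B)\cong
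   H_*(\Omega\cap J^{\ell_1},\Omega\cap J^{\ell_1}\setminus\mathcal B). \]
We apply the transfer of the covering and then $\Psi$. This shows that
$\sum_\sigma\sigma_*(\Psi\Phi)_*([Q]\times\zeta)$ vanishes in the homology of
the pair
\[ \big((\R^k\times P^k)\setminus(\{\one\}\times\widehat Z_0),\
        (\R^k\times P^k)\setminus(\{\one\}\times\widehat Z)\big). \]
By excision and the K\"unneth formula, this homology is
$H_{*-k}(P^k\setminus\widehat Z_0,P^k\setminus\widehat Z)$.

Finally, restoring the tails of the $w_j$ linearly deforms $\Psi\Phi$ to the
inclusion. During this homotopy the amplitudes stay close to $t_j$ and the
centers move by bounded amounts. By \eqref{eq:link} and the choice of $C_0$ it
is a homotopy of pairs, and the result follows.
\end{proof}

\section{The homology of the set of ground states}\label{sec:4}

\begin{proposition}\label{prop:finite}
If $I$ has finitely many critical values, then $H_*(P)$ is finite.
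\end{proposition}

\begin{proof}
A compact absolute neighborhood retract has the homotopy type of a finite
simplicial complex \cite{W}. So $P$ is $\Z^N$-equivariantly homotopy equivalent
to a simplicial complex $P'$ on which $\Z^N$ acts freely with finitely many
orbits of simplices. We transport $\beta$ to $P'$. The equivalences and the
homotopies change $\beta$ by bounded amounts.

In particular $H_*(P)$ is finitely generated over the noetherian ring
$R=\F_2[\Z^N]$. Suppose that it is infinite. Then there are a translation
$\tau$ and a class $h$ such that $\F_2[\tau]h$ is infinite, that is,
$h,\tau h,\tau^2h,\dots$ are linearly independent. On a product of copies of
$P$ or $P'$, we write $\tau_i$ for $\tau$ acting on the $i$-th factor.

We shall consider directed systems of chain complexes $A(d)$, $d\to\infty$, on
which the $\tau_i$ act with a bounded increase of $d$. We call such a system
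\emph{negligible} if for each large $d$ there are $d'$ and a nonzero polynomial
$\Delta$ in the $\tau_i$ such that $\Delta:H_*(A(d))\to H_*(A(d'))$ is zero. If
two terms of a short exact sequence are negligible, so is the third. The tensor
product of a negligible system with a system in other variables is negligible.

\medskip\noindent
{\sl Step 1: Let $X(d)\subset P^k$ be the set where two centers are at distance
less than $d$. For $k\ge2$ the chain complexes of $(P^k,X(d))$ form a
negligible system.}

\smallskip
Take all signs positive. By Theorem \ref{thm:split} the PS levels form a
locally finite set. By excision, each class in $H_*(P^k,X(d))$ comes from
$(\widehat Y,\widehat Y_0)$, where $Y\subset\{D\ge d-1\}$ is compact and
$Y_0=Y\cap\{D<d\}$. We apply Proposition \ref{prop:maps} with
\[ E_0=-C_0^{-1}g(d),\quad E_1=\max\{E_0,\max_YF^+\}<0,\quad
   Z=\{D\ge d'\},\quad Z_0=\emptyset, \]
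where $C_0^2k^2g(d')<g(d)$. For large $d$ we find that $\sum_\sigma\sigma_*$ is
zero from $H_*(P^k,X(d))$ to $H_*(P^k,X(d'))$.

Composing with a polynomial $f$ in the $\tau_i$ and increasing $d'$, we get
$\sum_\sigma\sigma(f)\sigma_*=0$. Distinct field automorphisms are linearly
independent, so there are polynomials $f_1,\dots,f_{k!}$ with
$\Delta=\det(\sigma(f_l))\ne0$. By Cramer's rule, $\Delta$ induces the zero
map.

\medskip\noindent
{\sl Step 2: Passage to connected clusters.}

\smallskip
Let $S$ be a finite set. To a cell $\kappa=\prod_{i\in S}\kappa_i$ of $(P')^S$
we associate the graph $\gamma_d(\kappa)$ on $S$ in which $i$ and $j$ are
joined if $\diam\beta(\kappa_i\cup\kappa_j)\le d$. For $d\le\infty$ let
$T_S(d)$ be the complex with basis the pairs $(\kappa,\gamma)$, where $\gamma$
is a set of edges of $\gamma_d(\kappa)$, and with differential
\[ (\kappa,\gamma)\mapsto(\partial\kappa,\gamma)
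   +\sum_{e\in\gamma}(\kappa,\gamma\setminus\{e\}). \]
The complex of subsets of a nonempty set is acyclic. Hence $T_S(d)$ computes
the homology of $(P')^S$ relative to the cells with
$\gamma_d(\kappa)\ne\emptyset$. For $|S|\ge2$ it is negligible by Step 1, and
$T_S(\infty)$ is acyclic. So $T_S(\infty)/T_S(d)$ is negligible. This is also
true, trivially, for $|S|=1$.

Let $U_S(d)$ be the quotient of $T_S(d)$ by the pairs for which the graph
$(S,\gamma)$ is disconnected. Filter $T_S(d)$ by the number of components of
$(S,\gamma)$. The graded pieces are direct sums of the complexes
$U_{S_1}(d)\otimes\dots\otimes U_{S_n}(d)$, one for each partition of $S$. By
induction on $|S|$ it follows that $U_S(\infty)/U_S(d)$ is negligible.

\medskip\noindent
{\sl Step 3: Conclusion.}

\smallskip
Let $|S|=k=N+1$. By Step 2 there are $\Delta\ne0$ and $d'$ such that
$M=\Delta H_*(U_S(\infty))$ lies in the image of $H_*(U_S(d'))$. A connected
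cluster has bounded diameter, so the basis of $U_S(d')$ has finitely many
orbits under the diagonal action of $\Z^N$. Thus $M$ is finitely generated over
$R$, acting diagonally. The $\tau_i$ are commuting $R$-linear endomorphisms of
$M$, so they are integral over $R$. Since $R$ has transcendence degree $N<k$,
some nonzero polynomial $\Delta'$ in $\tau_1,\dots,\tau_k$ annihilates $M$.

On the other hand $H_*(U_S(\infty))=H_*(P)^{\otimes k}\otimes E$, where $E$ is
the homology of the complex of connected graphs on $S$. Its Euler
characteristic is
$\sum_{\gamma\ {\rm connected}}(-1)^{|\gamma|}=(-1)^{k-1}(k-1)!$, so $E\ne0$.
By the choice of $h$, the polynomial $\Delta'\Delta$ does not annihilate
$h^{\otimes k}\otimes E$. This is a contradiction.
\end{proof}

For $Y\subset(\R^N)^k$, let $Y^\rho$ be the set obtained by moving each of the
$k$ points by at most $\rho$.

\begin{lemma}\label{lem:lift}
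Suppose that $H_*(P)$ is finite. There is $\rho>0$, independent of $k$, such
that for all $Y_0\subset Y\subset(\R^N)^k$ the image of $H_*(Y,Y_0)$ in
$H_*(Y^\rho,Y_0^\rho)$ is contained in
$\beta_*H_*(\widehat{Y^\rho},\widehat{Y_0^\rho})$.
\end{lemma}

\begin{proof}
Some lattice $\Gamma=n\Z^N$ acts trivially on $H_*(P)$. We construct, skeleton
by skeleton, an augmentation preserving chain map $\varphi$ from the cubical
chain complex of $\R^N$ to the singular complex of $P$. If $\varphi$ is defined
and $\Gamma$-equivariant on the $j$-skeleton, the obstruction to extending it,
after a change on the $j$-cells, lies in $H^{j+1}(\Gamma;\widetilde H_j(P))$.
The ring $H^*(\Gamma;\F_2)$ is generated in degree one, so the obstruction
vanishes on restriction to $2\Gamma$. After $N$ steps we obtain a chain map
$\varphi$ which is equivariant under $2^N\Gamma$.

By equivariance, $\beta_*\varphi$ sends each cube into a neighborhood of fixed
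size of that cube. So $\beta_*\varphi^{\times k}$ sends each product of $k$
cubes into the product of their neighborhoods. These products are convex. By
the acyclic carrier theorem, $\beta_*\varphi^{\times k}$ is chain homotopic to
the inclusion within them. It remains to apply $\varphi^{\times k}$ to a
cubical approximation of a relative cycle of $(Y,Y_0)$.
\end{proof}

\section{A balanced framework}\label{sec:5}

Let $\mathbb S$ be the unit sphere of $\|\cdot\|$. For $t\in\mathbb S$ we
denote by $t^*$ the differential of the norm at $t$ and by $H_t$ its Hessian,
and we write $H_t(\eta)=H_t(\eta,\eta)$. Note that
$1-t^*(t')\asymp|t-t'|^2$ on $\mathbb S$. In this section $q$ is a large
integer, and no constant depends on $q$.

\subsection{Shortest symmetric polygons}

A \emph{polygon} is a sequence $\xi_j\in\mathbb S$ with $\xi_{j+q}=-\xi_j$. We
write $\nabla\xi_j=\xi_j-\xi_{j-1}$. For a $q$-periodic sequence $\gamma$ with
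$\sum_1^q\gamma_j=0$ and $|\gamma_j|<q^{-3}$, let
\[ \theta=\theta(\gamma)=\min_\xi\max_j\big(\|\nabla\xi_j\|-\gamma_j\big),
   \qquad \theta_j=\theta+\gamma_j, \]
and let $\cK$ be the compact set of minimizers. Since $N\ge2$, the sphere is
connected and $\theta\asymp1/q$.

\begin{lemma}\label{lem:poly}
Let $\xi\in\cK$. Then $\nabla\xi_j=\theta_jt_j$ with $t_j\in\mathbb S$. There
are unique $q$-periodic sequences $T_j$ and $\omega_j$ with $\sum_1^qT_j=q$ and
\begin{equation}\label{eq:bal}
 T_jt_j^*-T_{j+1}t_{j+1}^*=\omega_j\xi_j^*.
\end{equation}
With $v_j=t_{j+1}-t_j$ and $h_j=H_{\xi_j}(t_j)\asymp1$, we have
\begin{equation}\label{eq:est}
\begin{gathered}
 T_j=1+O(\theta),\qquad \omega_j\asymp|v_j|\asymp\theta,\\
 \xi_j^*(v_j)=-\theta h_j+O(\theta^2),\qquad
 H_{t_j}(v_j)=\theta\omega_jh_j+O(\theta^3).
\end{gathered}
\end{equation}
Moreover $\|\xi_i-\xi_j\|\ge c\theta|i-j|$ for $|i-j|\le q$.
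\end{lemma}

\begin{proof}
Call the edge $j$ tight if its length is $\theta_j$. The multiplier rule gives
\eqref{eq:bal} with $T_j\ge0$, not all zero, and $T_j=0$ on edges which are not
tight. A tight edge is almost tangent to $\mathbb S$, so $t_j^*$ is independent
of $\xi_j^*$ and of $\xi_{j-1}^*$. Hence $T_j>0$ implies $T_{j+1}>0$. So all
edges are tight, and the multipliers are unique up to a factor.

Taylor's formula at $\xi_j$ gives
\[ \xi_j^*(t_j)=\tfrac\theta2H_{\xi_j}(t_j)+O(\theta^2),\qquad
   \xi_j^*(t_{j+1})=-\tfrac\theta2H_{\xi_j}(t_{j+1})+O(\theta^2). \]
In particular $|v_j|\ge c\theta$. Applying \eqref{eq:bal} to $-v_j$ we get
\begin{equation}\label{eq:vv}
 T_j(1-t_j^*(t_{j+1}))+T_{j+1}(1-t_{j+1}^*(t_j))=-\omega_j\xi_j^*(v_j),
\end{equation}
so $\theta\omega_j\asymp(T_j+T_{j+1})|v_j|^2$. Applying \eqref{eq:bal} to $t_j$
then gives $T_j-T_{j+1}=O(\theta\omega_j)$, and taking norms in \eqref{eq:bal}
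gives $\omega_j\le CT_j|v_j|$. Therefore $|v_j|\asymp\theta$,
$\omega_j\asymp\theta T_j$ and $T_{j+1}/T_j=1+O(\theta^2)$. With \eqref{eq:vv}
this proves \eqref{eq:est}.

If the last assertion failed for a small $c$, we could place the vertices
between $\xi_i$ and $\xi_j$ evenly on a shortest arc of $\mathbb S$, and move
their antipodes accordingly. This would give a minimizer with an edge which is
not tight.
\end{proof}

The Hessian of $\sum_1^qT_j\|\nabla\xi_j\|$ at $\xi\in\cK$ is
\[ Q(\eta)=\sum_{j=1}^q\Big(\frac{T_j}{\theta_j}H_{t_j}(\nabla\eta_j)
   -\omega_jH_{\xi_j}(\eta_j)\Big),\qquad
   \eta_j\in\ker\xi_j^*,\quad\eta_0=-\eta_q. \]
Let $O'$ be the set of polygons near $\cK$ for which
$\|\nabla\xi_j\|-\theta_j$ does not depend on $j$. It is a manifold, because
the multipliers are unique and their sum is not zero. We put
\[ W_j=\ker\xi_j^*\cap\ker t_j^*=\ker\xi_j^*\cap\ker t_{j+1}^*,\qquad
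   W=\bigoplus_{j=1}^qW_j. \]
Each $W_j$ has dimension $N-2$. As $W$ is tangent to $O'$, minimality gives
\begin{equation}\label{eq:Qpos}
 Q\ge0\quad\hbox{on }W.
\end{equation}

\begin{lemma}\label{lem:irr}
One can choose $\gamma$ so that $1,\theta_1,\dots,\theta_q$ are linearly
independent over $\mathbb Q$.
\end{lemma}

\begin{proof}
Otherwise, by Baire's theorem, one rational relation holds on an open set of
$\gamma$, and $\theta(\gamma)$ is affine there. Fix $\gamma$ in this set and
$\xi\in\cK$. The edge lengths of a nearby polygon can be written as
$\theta'+\gamma_j'$, and $\theta'-\theta(\gamma')\ge0$. So a linear combination
of the edge lengths, with coefficients of sum one, has a local minimum at
$\xi$. By uniqueness its coefficients are $T_j/q$. Hence $Q\ge0$ for all
$\eta$.

Now let $\eta$ be supported at one vertex, with
$\eta_j=t_j+\lambda v_j\in\ker\xi_j^*$. Then $\lambda=\frac12+O(\theta)$, and
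\eqref{eq:est} gives
\[ Q(\eta)=\frac1{2\theta}H_{t_j}(v_j)-\omega_jh_j+O(\theta^2)
   =-\frac12\omega_jh_j+O(\theta^2)<0, \]
a contradiction.
\end{proof}

We fix such a $\gamma$ from now on.

\subsection{The wheel}

A \emph{wheel} consists of nodes $x_j,x_j'\in\R^N$, $j\in\Z/2q\Z$, taken up to
translation. Its \emph{bars} are the hub edges $[x_{j-1},x_j]$, the rim edges
$[x_{j-1}',x_j']$ and the spokes $[x_j,x_j']$. In the language of tensegrities
\cite{CW}, the rim edges will be \emph{struts} and the other bars will be
\emph{cables}. We denote by $L=(L_e)$ the vector of the lengths of the bars. A
wheel is \emph{admissible} if
\begin{itemize}
\item[(A1)] bars without a common node are disjoint;
\item[(A2)] the unit directions $u,u'$ of two bars issuing from the same node
satisfy $\|\lambda u-\lambda'u'\|>1$ for all $\lambda,\lambda'\ge1$.
\end{itemize}
These conditions are open. We choose large integers $\Lambda$, $\mu$ and $q$,
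in this order, and put $\lambda_j=\Lambda\theta_j+\mu$ if $j\equiv1$ modulo
$q$, and $\lambda_j=\Lambda\theta_j$ otherwise. To $\xi\in O'$, with edge
directions $t_j$, we associate the wheel
\[ \nabla x_j=\lambda_jt_j,\qquad x_{j+q}=-x_j,\qquad x_j'=x_j+\xi_j. \]
In this way we regard $\cK$ and $O'$ as sets of wheels. All wheels in $\cK$
have the same length vector $L^0$. Its entries are $\lambda_j$ on the hub,
$\lambda_j+\theta_j$ on the rim and $1$ on the spokes.

\begin{lemma}\label{lem:adm}
The wheels in $\cK$ are admissible.
\end{lemma}

\begin{proof}
The directions at a node are $-t_j$, $t_{j+1}$ and $\pm\xi_j$. If
$\xi,t\in\mathbb S$ and $\xi^*(t)=0$, then
$\|\lambda\xi\pm\lambda't\|>\lambda$ for $\lambda'>0$, by strict convexity.
With \eqref{eq:est} and compactness this gives (A2) for large $q$.

Take the origin at $\frac\mu2t_1$. Then $x_j=\Lambda\xi_j$ and
$x_j'=(\Lambda+1)\xi_j$ for $1\le j\le q$. By Lemma \ref{lem:poly} the radial
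projection of the polygon is a simple curve, so the bars between these nodes
satisfy (A1). The other half of the wheel is far away, since $\mu\gg\Lambda$.

The four remaining long bars lie on distinct parallel lines. Two of them start
from $x_1$ and $x_1'$ in the direction $-t_1$. They leave the ball of radius
$\Lambda+1$ within a distance $C\sqrt\Lambda$. Until then their radial
projections are $C/\sqrt\Lambda$-close to $\xi_1$. By Lemma \ref{lem:poly},
only the initial part of the arc $\xi_1,\dots,\xi_q$ enters this region, and it
runs almost in the opposite direction $t_1$. So these two bars meet no other
bar there, except at their ends. The other ends are treated in the same way.
\end{proof}

By \eqref{eq:bal}, a wheel $\xi\in\cK$ is a critical point of
$S(\xi)\cdot L$, where the \emph{stress} $S(\xi)$ equals $T_j$ on the rim,
$-T_j$ on the hub and $-\omega_j$ on the spokes. At each node the three
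covectors in \eqref{eq:bal} are pairwise independent. So $S(\xi)$ spans the
annihilator of the image of $dL$.

\subsection{A normal form}

\begin{proposition}\label{prop:nf}
Let $O\subset O'$ be a small compact neighborhood of $\cK$ with smooth,
possibly empty, boundary. There are Euclidean vector bundles $\mathcal Z_\pm$
over $O$ and a smooth function $\Theta(L,o)$, defined for $o\in O$ and $L$ in a
convex conical neighborhood of $L^0$, with the following properties.
\begin{itemize}
\item[(i)] The solutions $(L,o,z_+,z_-)$, with $z_\pm\in(\mathcal Z_\pm)_o$
small, of
\begin{equation}\label{eq:nf}
 \Theta(L,o)=|z_+|^2-|z_-|^2
\end{equation}
parametrize homeomorphically a set of admissible wheels, $L$ being the length
vector. Those with $o\notin\partial O$ form an open neighborhood of $\cK$.
\item[(ii)] $\Theta$, $o$ and $z_\pm$ are invariant under dilations.
\item[(iii)] $\Theta(L^0,o)\le0$, with equality exactly for $o\in\cK$. For
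$o\in\cK$ we have $\nabla_L\Theta(L^0,o)=S(o)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\one$ be the vector equal to $1$ on the struts and $0$ on the cables.
Since $S\cdot\one=2q\ne0$, the map $L$ modulo $\R\one$ is a submersion near
$\cK$. So the wheels near $\cK$ with $L=L^0+\vartheta\one$, $\vartheta\in\R$,
form a manifold $\cM\supset O'$. On $O'$ we have $\vartheta\ge0$, with equality
exactly on $\cK$.

\medskip\noindent
{\sl Step 1: A normal bundle of $O'$ in $\cM$ on which $d\vartheta=0$.}

\smallskip
The involution $(x_j,x_j')\mapsto(-x_{j+q},-x_{j+q}')$ preserves $\cM$ and
$\vartheta$ and fixes $O'$. Along $O'$ it splits $T\cM$ into $q$-periodic and
$q$-antiperiodic variations. Let $\mathcal Z_1$ be the bundle of periodic
variations. By symmetry $d\vartheta=0$ on $\mathcal Z_1$.

For a variation put $\eta_j=\dot x_j'-\dot x_j$ and $f_j=\nabla\dot x_j$. Then
$\xi_j^*(\eta_j)=0$, $t_j^*(f_j)=0$ and $t_j^*(\nabla\eta_j)=\dot\vartheta$.
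Hence the antiperiodic variations form the bundle $TO'\oplus\mathcal Z_2$,
where $\mathcal Z_2$ is defined by $\eta=0$, and $d\vartheta=0$ on
$\mathcal Z_2$.

At a point of $\cK$ the Hessian of $2q\vartheta$ is
\begin{equation}\label{eq:hess}
 \sum_{j=1}^{2q}\Big(\frac{T_j}{\lambda_j+\theta_j}H_{t_j}(f_j+\nabla\eta_j)
 -\frac{T_j}{\lambda_j}H_{t_j}(f_j)-\omega_jH_{\xi_j}(\eta_j)\Big).
\end{equation}
It is negative definite on the variations with $\eta=0$, in particular on
$\mathcal Z_2$. By symmetry, $\mathcal Z_1$ and $\mathcal Z_2$ are orthogonal
for it. In the next two steps we show that it is nondegenerate on
$\mathcal Z_1$.

\medskip\noindent
{\sl Step 2: Elimination of $f$.}

\smallskip
For a periodic variation, \eqref{eq:bal} gives
$T_jt_j^*(\eta_j)=T_{j+1}t_{j+1}^*(\eta_{j+1})$. This quantity is also
antiperiodic, so it vanishes. Thus $\mathcal Z_1$ consists of all $\eta\in W$
and $f_j\in\ker t_j^*$ with $\sum_1^qf_j=0$, where now $\eta_0=\eta_q$.

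We sum \eqref{eq:hess} over one period and substitute
$f_j=\Lambda\nabla\eta_j+\zeta_j$, so that $\sum_1^q\zeta_j=0$. For
$2\le j\le q$ the first two terms become
\[ \frac{T_j}{\theta_j}\Big(H_{t_j}(\nabla\eta_j)
   -\frac{H_{t_j}(\zeta_j)}{\Lambda(\Lambda+1)}\Big). \]
For $j=1$, with $b=\eta_1-\eta_q$, they become
\[ T_1\Big(\frac{H_{t_1}((\Lambda+1)b+\zeta_1)}{\mu+(\Lambda+1)\theta_1}
   -\frac{H_{t_1}(\Lambda b+\zeta_1)}{\mu+\Lambda\theta_1}\Big)
   \le\frac C\mu\big(\Lambda|b|^2+|b||\zeta_1|\big). \]
Maximizing over $\zeta$, we obtain a quadratic form $Q_0(\eta)+Q_1(b)$ on $W$,
where
\[ Q_0(\eta)=\sum_{j=2}^q\frac{T_j}{\theta_j}H_{t_j}(\nabla\eta_j)
   -\sum_{j=1}^q\omega_jH_{\xi_j}(\eta_j),\qquad
   \frac c\mu|b|^2\le Q_1(b)\le\frac{C\Lambda}\mu|b|^2. \]
Here $c$ and $C$ depend only on the norm. The lower bound follows by taking
$\zeta=0$. The upper bound follows from
$\sum_2^q|\zeta_j|^2/\theta_j\ge c|\zeta_1|^2$ and $\mu\ge\Lambda$.

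\medskip\noindent
{\sl Step 3: $Q_0+Q_1$ is nondegenerate.}

\smallskip
We find a negative definite subspace of dimension $N-2$ and a positive definite
subspace of codimension $N-2$. Given $\eta_1\in W_1$, define
\[ \eta_j=\eta_{j-1}+\psi_j\big(t_{j+1}-t_j^*(t_{j+1})t_j\big),
   \qquad 2\le j\le q, \]
with $\psi_j$ chosen so that $\xi_j^*(\eta_j)=0$. The vector in parentheses
lies in $\ker t_j^*$ and equals $v_j+O(\theta^2)$. So $\eta\in W$. Since
$\xi_j^*(\eta_{j-1})=\theta H_{\xi_j}(t_j,\eta_{j-1})
+O(\theta^2|\eta_{j-1}|)$, we get from \eqref{eq:est} that
$|\eta_j|\asymp|\eta_1|$ and
$\psi_j=H_{\xi_j}(t_j,\eta_j)/h_j+O(\theta|\eta_1|)$. Therefore
\[ Q_0(\eta)=\sum_{j=2}^q\omega_j\Big(\frac{H_{\xi_j}(t_j,\eta_j)^2}{h_j}
   -H_{\xi_j}(\eta_j)\Big)+O(\theta|\eta_1|^2)\le-c|\eta_1|^2. \]
The last inequality is the strict Cauchy--Schwarz inequality, as $W_j$ is
uniformly transverse to the span of $\xi_j$ and $t_j$. For $\mu\gg\Lambda$ the
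form $Q_0+Q_1$ is negative definite on these $\eta$.

Next consider the subspace on which $-\eta_q$ is the orthogonal projection of
$\eta_1$ to $W_q$. The spaces $W_q=W_0$ and $W_1$ are $O(\theta)$-close, so
$|\eta_1+\eta_q|\le C\theta|\eta_1|$ and
\[ Q_0(\eta)+Q_1(b)\ge Q(\eta)+(c/\mu-C\theta)|\eta_1|^2. \]
For large $q$ this is nonnegative, by \eqref{eq:Qpos}. If it vanishes, then
$\eta_0=\eta_1=0$ and $\eta$ lies in the kernel of $Q|_W$. If
$\eta_{j-1}=\eta_j=0$, the kernel equation at $j$ says that
$H_{t_{j+1}}(\eta_{j+1},\cdot)=0$ on $W_j$. As $W_{j+1}$ is close to $W_j$,
this forces $\eta_{j+1}=0$. So $\eta=0$.

\medskip\noindent
{\sl Step 4: Conclusion.}

\smallskip
Take a tubular neighborhood of $O$ in $\cM$ with fibers tangent to
$\mathcal Z_1\oplus\mathcal Z_2$. If $O$ is small, each $o\in O$ is a
nondegenerate critical point of $\vartheta$ in its fiber. Now consider the
wheels whose cables have the same total length as in $L^0$. Write
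$L=L'+\vartheta\one$, where the struts of $L'$ have the same total length as in
$L^0$. Near $O$ these wheels form the product of $\cM$ with a neighborhood of
$L'=L^0$. The Morse lemma with parameters $(L',o)$ gives fiber coordinates in
which
\[ 2q\big(\vartheta-\vartheta_0(L',o)\big)=|z_+|^2-|z_-|^2,\qquad
   \vartheta_0(L^0,o)=\vartheta(o). \]
We call the left side $\Theta(L,o)$ and extend everything by dilations.
Differentiating \eqref{eq:nf} at $o\in\cK$ shows that $\nabla_L\Theta$
annihilates the image of $dL$. Since $\nabla_L\Theta\cdot\one=2q$, it equals
$S(o)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:6}

We now replace each bar of the wheel by a chain of bumps.

\begin{proposition}\label{prop:levels}
Suppose that $H_*(P)$ is finite. There is $C_*>1$ such that, for every small
$\delta>0$ and every $n\ge n(\delta)$, there is a PS level $kc_0+E$ with $k$ an
integer and
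\[ 2\le k\le C_*n,\qquad e^{-C_*n/\delta}\le E\le e^{-n/(C_*\delta)}. \]
\end{proposition}

\begin{proof}
The integers $\Lambda$ and $\mu$ are fixed. We choose $q$ large, then $O$ and a
number $\kappa>0$ small, then $\delta$ small, and finally $n$ large. The
constants $c,C$ do not depend on these choices. The constants $c_q,C_q$ do not
depend on $\delta$ or $n$.

\medskip\noindent
{\sl Step 1: The number of bumps on each bar.}

\smallskip
By Lemma \ref{lem:irr} and Weyl's equidistribution theorem, there are even
integers $M\in[n,2n]$ and $n_j=n_{j+q}$ with
$\delta<n_j-M\theta_j<2\delta$. Let $m_e=M$ on the spokes. On the hub edge $j$
let $m_e=\Lambda n_j$, and on the rim edge $j$ let $m_e=(\Lambda+1)n_j$. To
both of these numbers we add $\mu M$ if $j=1$ or $j=q+1$, and we add $2$ if
$j=2$. Then all $m_e$ are even, $m-ML^0$ is bounded as $n\to\infty$, and
\[ S(o)\cdot(m-ML^0)=\sum_{j=1}^{2q}T_j(n_j-M\theta_j)\in(2q\delta,4q\delta)
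   \qquad\hbox{for }o\in\cK. \]
Let $\e=\max_O\Theta(m,\cdot)$, attained at $o^*$. By Proposition
\ref{prop:nf}(iii), $o^*$ approaches $\cK$ as $n\to\infty$. A first order
expansion in $L$ then gives
\begin{equation}\label{eq:eps}
 q\delta\le M\e\le5q\delta,\qquad \Theta(m,\cdot)<0\ \hbox{ on }\partial O.
\end{equation}

Subdivide each bar $e$ into $m_e$ \emph{bonds}. This gives a graph with
$k\le CqM$ vertices. The nodes and the vertices on cables get the sign $+$.
Along each strut the signs alternate. An automorphism of this signed graph
preserves the hub and the numbers $m_e$. Since $\lambda_1,\dots,\lambda_q$ are
distinct, and the edges $2$ and $q+2$ differ, it is the identity.

\medskip\noindent
{\sl Step 2: Coordinates on configurations.}

\smallskip
Let $y\in(\R^N)^k$ be a placement of the vertices whose nodes form a wheel
$(L,o,z_+,z_-)$. Let $b_i$ be the lengths of the bonds. Let $d$ be their mean
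over the struts and $d'$ their mean over the cables. We put $f^s=(b_i/d-1)$ on
the struts and $f^c=(b_i/d'-1)$ on the cables.

On a bar $e$ with direction $t$, we write the bonds as
$b_i(\phi(\zeta_i)t+\zeta_i)$, with $\zeta_i\in\ker t^*$ small and
$\sum b_i\zeta_i=0$. Here $1-\phi$ is convex and
$1-\phi(\zeta)\asymp|\zeta|^2$. Let $w_e$ be the positive multiple of
$(b_i\zeta_i)_i$ for which
\[ L_e=\sum_{i\in e}b_i\phi(\zeta_i)=(1-|w_e|^2)\sum_{i\in e}b_i. \]
For given $b$, the map $\zeta\mapsto w_e$ is a radial homeomorphism near $0$.
Identifying nearby hyperplanes isometrically, we regard $w_e$ as a vector in a
Euclidean bundle over $O$. We collect the $w_e$ of the struts in $w^s$ and
those of the cables in $w^c$. With $|\cdot|_1$ the $\ell^1$ norm, let
\[ N_A=|f^c|_1+M|w^s|^2+M|z_+|^2,\qquad N_B=|f^s|_1+M|w^c|^2+M|z_-|^2. \]

Assume $N_A,N_B\le\kappa$. As $\Theta$ decreases strictly when the cables are
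lengthened, \eqref{eq:nf} determines $d'/d$ continuously from $(f,w,z,o)$.
These variables, together with $d$ or $d'$, are thus coordinates on
configurations modulo translations. If $O$ and $\kappa$ are small, the bonds
have almost equal lengths, and $|\zeta_i|\le C\sqrt\kappa$. By (A1) and (A2)
there is then $\nu=\nu(q)>0$ such that
\begin{equation}\label{eq:far}
 \|y_j-y_l\|\ge(1+\nu)\max_ib_i\quad
 \hbox{if $j\ne l$ are not joined by a bond.}
\end{equation}
We only use scales $d,d'\ge d_0/2$, where $d_0=1/\e\ge M/(5q\delta)$. So the
pairs in \eqref{eq:far} contribute less than $g(\max b_i)$ to $\cR+\cA$. For
small $\delta$ we also have $D(y)\ge R_1+k+2\rho$, with $\rho$ from Lemma
\ref{lem:lift}.

In the variables $(f,w,z,o)$ we define
\[ A=\{N_A\le\kappa,\ N_B=0\},\qquad B=\{N_A=0,\ N_B\le\kappa,\ o=o^*\}. \]
Thus $A$ is a disc bundle over $O$ and $B$ is a disc. We shall use the
following consequence of Jensen's inequality. For small numbers $u_i$ and
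positive weights $\hat\chi_i$ of sum one,
\begin{equation}\label{eq:gibbs}
 \sum_ig(d(1+u_i))\ge\frac12g(d)
 \exp\Big(-\sum_i\hat\chi_i\log\hat\chi_i-d\sum_i\hat\chi_iu_i\Big).
\end{equation}

\medskip\noindent
{\sl Step 3: Estimates on $A$.}

\smallskip
On $A$ all strut bonds have length $d$, so $\cR\le CMg(d)$. Write the cable
bonds as $b_i=d(1+u_i)$. The mean value theorem between $m$ and $L/d$ turns
\eqref{eq:nf} into
\[ \sum_i\chi_iu_i=\Theta(m,o)-|z_+|^2
   -\sum_{e\ {\rm strut}}\chi_em_e|w_e|^2. \]
Here $\chi_e$ is a value of $|\partial\Theta/\partial L_e|$, and
$\chi_i=\chi_e$ for $i\in e$. By Proposition \ref{prop:nf} and \eqref{eq:est},
\begin{equation}\label{eq:chi}
 \chi_i\asymp\frac1M\ \hbox{ on the hub and the rim},\qquad
 \chi_i\asymp\frac1{qM}\ \hbox{ on the spokes}.
\end{equation}
We replace $\chi_i$ by $\chi_i(1-\frac12\operatorname{sgn}u_i)$. This preserves
\eqref{eq:chi}, and since $|f^c|_1\le C|u|_1$ it gives
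\[ \sum_i\chi_iu_i\le\Theta(m,o)-c_qN_A/M. \]
The right side is at most $\e$ on $A$. By \eqref{eq:eps} it is negative on
$\partial A$ if $\delta$ is small.

By \eqref{eq:chi}, the weights of the cable bonds have total sum $\asymp1$, and
so do those of the spokes alone. The normalized weights therefore satisfy
$-\sum\hat\chi_i\log\hat\chi_i\ge\log M+c\log q-C$. Hence \eqref{eq:gibbs}
yields
\[ \cA\ge c\,q^{c}Mg(d)\qquad\hbox{on }A\times\{d=d_0\}\hbox{ and on }
   \partial A\times\{d\ge d_0\}. \]
We fix $q$ so large that $F^+<0$ on these two sets, even after each point is
moved by at most $\rho$. This is possible because $C_0$ and $\rho$ do not
depend on $k$. With the same margin, $F^+\le C_1Mg(d)$ on
$A\times\{d\ge d_0\}$ for some $C_1\ge1$.

\medskip\noindent
{\sl Step 4: Estimates on $B$.}

\smallskip
On $B$ all cable bonds have length $d'$, so $\cA\le CqMg(d')$. Write the strut
bonds as $b_i=d'(1+u_i)$. The computation of Step 3 now gives
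$\sum\chi_iu_i\le-\e-c_qN_B/M$, and \eqref{eq:gibbs} yields
\[ \cR\ge cMg(d')\exp\big(cd'(\e+c_qN_B/M)\big). \]
We deduce that
\begin{equation}\label{eq:B}
 F^->C_1Mg(d')\qquad\hbox{on }B\times\{d'=d_1\}\hbox{ and on }
 \partial B\times\{d'\ge d_0\},
\end{equation}
where $d_1=C_qd_0$ with $C_q\ge2$ large. On the second set we use that
$d_0/M\ge1/(5q\delta)$ and that $\delta$ is small.

\medskip\noindent
{\sl Step 5: Linking.}

\smallskip
Let $E_0=g(d_1)$ and $E_1=C_1Mg(d_0)$, and choose $d_2\ge2d_1$ with
$C_1Mg(d_2)\le E_0$. Let $\widetilde A=A\times\{d_0\le d\le d_2\}$, with one
node placed at the origin. This is a compact manifold with boundary in
$(\R^N)^k$. Let $\widetilde B$ be the set of all translates of configurations
in
\[ \big(B\times\{d'=d_1\}\big)\cup
   \big(\partial B\times\{d_0\le d'\le d_1\}\big). \]
It is a closed subset of $(\R^N)^k$ and a topological manifold, whose boundary
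is the part where $d'=d_0$. We put
\[ Y=\widetilde A^\rho,\qquad Y_0=(\partial\widetilde A)^\rho,\qquad
   Z=\bigcup_{\sigma\in\fS}\sigma\widetilde B,\qquad
   Z_0=\bigcup_{\sigma\in\fS}\sigma\,\partial\widetilde B. \]
By Step 3 and \eqref{eq:B}, these sets satisfy \eqref{eq:link}.

By \eqref{eq:far} a configuration determines its bonds, and the signed graph
has no nontrivial automorphism. So for $\sigma\ne{\rm id}$ the set
$\sigma\widetilde B$ meets neither $\widetilde A$ nor $\widetilde B$. The sets
$\widetilde A$ and $\widetilde B$ meet at exactly one point, where
$N_A=N_B=0$, $o=o^*$ and $d'=d_1$. Near this point they are complementary
coordinate subspaces. Hence $\sum_\sigma\sigma_*[\widetilde A]$ has
intersection number $1$ modulo $2$ with $\widetilde B$. It is therefore nonzero
in $H_*((\R^N)^k\setminus Z_0,(\R^N)^k\setminus Z)$.

By Lemma \ref{lem:lift}, $[\widetilde A]=\beta_*\zeta$ for some
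$\zeta\in H_*(\widehat Y,\widehat Y_0)$. Then
$\sum_\sigma\sigma_*\zeta\ne0$, and Proposition \ref{prop:maps} gives a PS
level $kc_0+E$ with $E_0\le E\le E_1$. The bounds on $E$ follow from
\eqref{eq:eps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $c_0,\dots,c_{l-1}$ are all the nonzero critical values of $I$. By
Proposition \ref{prop:finite}, $H_*(P)$ is finite. Fix a small $\delta$. For
large $n$ we apply Proposition \ref{prop:levels} with each of the numbers
$(2C_*^2)^{-i}\delta$, $0\le i\le l$. This gives PS levels $k_ic_0+E^{(i)}$
with $k_i\le C_*n$ and
\begin{equation}\label{eq:lac}
 0<E^{(i+1)}\le e^{-C_*n/\delta}E^{(i)},\qquad 0\le i<l.
\end{equation}
By Theorem \ref{thm:split}, each $E^{(i)}$ is a combination of
$c_0,\dots,c_{l-1}$ with integer coefficients of size $O(n)$. By Cramer's rule,
these $l+1$ vectors of $\Z^l$ satisfy a nontrivial linear relation with integer
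coefficients $\nu_i=O(n^l)$. So $\sum_i\nu_iE^{(i)}=0$. If $i$ is the first
index with $\nu_i\ne0$, then
\[ E^{(i)}\le Cn^l\sum_{j>i}E^{(j)}. \]
For large $n$ this contradicts \eqref{eq:lac}.
\end{proof}

\end{document}
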